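\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Thick-thin conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\rk}{rk}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\K{\mathcal K}
\def\HH{\mathcal H}

\title[Thick parts are not peripheral]{Thick parts of manifolds of nonpositive curvature are not peripheral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the thick-thin conjecture of Avramidi and Nguyen Phan for complete, finite volume $n$-manifolds of bounded nonpositive curvature that have no arbitrarily short closed geodesics or are real analytic: the thick part cannot be homotoped into the thin part. The reason is that the geodesic segments that begin and end in the cusps form, modulo the constant ones, a space with no homology above degree $n-2$.
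\end{abstract}
\maketitle

\section{Introduction}
Throughout this paper $M$ is a connected, noncompact, complete Riemannian $n$-manifold of finite volume whose sectional curvatures lie in $[-1,0]$. The points on noncontractible loops of length less than $\epsilon$ make up the thin part $M_{<\epsilon}$. The rest is the thick part $M_{\geq\epsilon}$, which is compact. We want to know how much of $M$ can be moved into the thin part when $\epsilon$ is small.

If $M$ is hyperbolic, then not even a closed geodesic can be moved there. If $M$ is a product of two cusped surfaces, then every loop can. If $M$ is arithmetic of rational rank $k$, then every complex of dimension less than $k$ can. Still, in a locally symmetric space something always stays behind: Pettet and Souto \cite{PS} used arithmeticity and the rational Tits building to show that periodic maximal flats cannot be homotoped into the end.

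In variable curvature, Farb conjectured that some loop stays behind if $M$ has geometric rank one and is \emph{tame}, that is, homeomorphic to the interior of a compact manifold. This holds for $n\leq3$. Avramidi and Nguyen Phan \cite{AN2} disproved it for each $n\geq4$ and proposed the following in its place.

\begin{conjecture}[\cite{AN2}]
If $M$ is tame, then some compact subset of $M$ cannot be homotoped out of every compact set.
\end{conjecture}

They checked this for their examples by finding two cycles with nonzero intersection number. A general $M$ offers no such cycles to work with. Any proof also has to use the lower curvature bound, since the product of a closed hyperbolic surface with $\R$ has a complete, finite volume metric of negative curvature \cite{NP}.

Call a loop \emph{parabolic} if it is freely homotopic neither to a point nor to a closed geodesic. We say that $M$ has \emph{parabolic ends} if, for every $\epsilon>0$, all points outside some compact set lie on parabolic loops of length less than $\epsilon$. This is the case if
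\begin{itemize}
\item $M$ has no arbitrarily short closed geodesics, or
\item the curvature is negative, or
\item the metric is real analytic.
\end{itemize}
The first is the standing assumption of \cite{AN1}, and these three are the classical conditions under which Gromov and Schroeder proved tameness \cite{Gr,BGS}. All three imply the criterion in Proposition \ref{criterion}. We prove the conjecture for manifolds with parabolic ends.

\begin{theorem}\label{main}
Suppose $M$ has parabolic ends. Then, for all sufficiently small $\epsilon$, the inclusion $M_{\geq\epsilon}\hookrightarrow M$ is not homotopic to a map into $M_{<\epsilon}$.
\end{theorem}

The obstruction survives modulo every prime, and this leads to a stronger statement about the compactification of $M$.

\begin{theorem}\label{degree}
Suppose $M$ has parabolic ends and is the interior of a compact, oriented, smooth manifold $\overline M$. Let $M'$ be any compact, oriented, smooth $n$-manifold, and let $f\colon M'\to\overline M$ be a homotopy equivalence with $f(\partial M')\subset\partial\overline M$. Then $f$ has degree $\pm1$, and it induces a homology isomorphism between the boundaries of the universal covers.
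\end{theorem}

\begin{remark}
The homotopy inverse is not assumed to respect the boundary. The conclusion fails for the product of a closed manifold with an interval, which can be folded onto one boundary component. Products are also the exception in Waldhausen's theorem on boundary preserving maps of Haken $3$-manifolds \cite{Wa}.
\end{remark}

\subsection*{Collapse for pairs of points}
Let $X$ be the universal cover of $M$ and let $\Gamma=\pi_1M$. Put
\[
T_\epsilon=\{x\in X\mid d(x,\gamma x)<\epsilon\text{ for some parabolic }\gamma\in\Gamma\}.
\]
If there are no closed geodesics of length less than $\epsilon$, this is the preimage of $M_{<\epsilon}$. The quotient $(T_\epsilon\times T_\epsilon)/\Gamma$ is then the space of geodesic segments in $M$ with both endpoints in the thin part, and the diagonal $\Delta\subset T_\epsilon\times T_\epsilon$ corresponds to the constant segments. Both theorems come from the following one.

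\begin{theorem}\label{pairs}
There is $\epsilon_n>0$, depending only on $n$, with the following property. If $M$ has parabolic ends and $\epsilon\leq\epsilon_n$, then for every $\Gamma$-module $V$
\[
H_q\big((T_\epsilon\times T_\epsilon)/\Gamma,\ \Delta/\Gamma;\ V\big)=0\qquad\text{for all }q\geq n-1.
\]
\end{theorem}

\begin{remark}
The half dimensional vanishing theorem of \cite{AN1} is what one sees of Theorem \ref{pairs} after forgetting the group action. Take $V=\F\Gamma$ for a field $\F$, and suppose the top nonzero homology of $T_\epsilon$ over $\F$ is in degree $k>0$. Then $H_{2k}(T_\epsilon\times T_\epsilon,\Delta;\F)\neq0$ by the K\"unneth formula, so $k\leq\lfloor n/2\rfloor-1$. Products of cusped surfaces have $2k=n-2$, so the range in Theorem \ref{pairs} cannot be improved.
\end{remark}

\subsection*{What is left of the conjecture}
By Proposition \ref{criterion}, if $M$ does not have parabolic ends, then for every $\epsilon$ it contains an open set filled by mutually homotopic closed geodesics of length less than $\epsilon$. Gromov's infinite graph manifolds \cite{Gr} are like this, but they are not tame. We do not know whether a tame manifold can be like this, and we do not prove the conjecture in that case.

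\subsection*{What is borrowed}
The plan of sending chains of nilpotent groups to simplices at infinity, with dimension bounded by rank, is from \cite{AN1}. So is the argument that proves Lemma \ref{diverge}. We also use centers of mass at infinity \cite{BGS} and the local structure of manifolds of bounded curvature \cite{CFG,GMR}. These two results are stated in Section \ref{setup}.

\medskip
\noindent\textbf{On Section \ref{outline}.} The next section explains informally where the number $n-2$ comes from and what gets in the way. The proofs start in Section \ref{setup} and do not depend on it.

\section{A dimension count, its problems and their solutions}\label{outline}

Suppose $M$ could be homotoped into its end. The tracks of the points of a cross section of the end would form an $(n-1)$-cycle of segments. Their initial points go once around the end, while their terminal points form a cycle that bounds in the end. A cycle of constant segments cannot do that. So we would like to see that the space of segments is only $(n-2)$-dimensional away from the constant ones.

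\medskip
\noindent\textbf{The count.} Near a thin point the short loops generate a virtually nilpotent group, say of rank $r$. There are two economical ways to record such a point. One is to remember only a weighted chain of subgroups, which takes at most $r-1$ parameters. The other is to remember its position in a cross section modulo the $r$ collapsed directions, which takes at most $n-1-r$ parameters. If we record one endpoint of a segment in the first way and the other endpoint in the second way, then we use
\[
(r-1)+(n-1-r)=n-2
\]
parameters.

The first \underline{problem} is that the two endpoints have different ranks. The chain has to be used at the endpoint of smaller rank, and the two possible choices do not fit together where the ranks cross. The \underline{solution} is to take turns. If the second endpoint has rank at most $r$ on the whole cycle, then the count lets us discard everything where the first endpoint has rank at least $r$. Now the first endpoint has rank at most $r-1$ on the whole cycle, and we exchange the roles. After $n$ turns nothing is left.

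\medskip
\noindent\textbf{Directions that do not unwrap.} The collapsed directions at one endpoint can be ignored only if they unwrap in the space of segments. They fail to do so when an element of the nilpotent group at one endpoint fixes the chain at the other. If this element is parabolic there is no harm, because we can use it to shrink the segment to a constant one with the endpoints staying thin.

The second \underline{problem} is that the element might be semisimple. Think of a flat circle bundle over a cusped surface, with irrational holonomy around the cusps. The fiber is a product of short loops in every cusp, and it never unwraps. The \underline{solution} is to count ranks modulo semisimple elements. For this we need to identify two nested groups that differ only by semisimple elements, and we do that by finding a center of mass at infinity that cannot tell them apart.

\medskip
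\noindent\textbf{Scales.} The last \underline{problem} is that ``short'' depends on a threshold, and the collapsed directions change from place to place. The \underline{solution} is to prove vanishing on one small ball at a time, at the price of changing the threshold, and to pay that price $n$ times.

\section{Setup and notation}\label{setup}

\subsection{Isometries}
For $\gamma\in\Gamma$ let $d_\gamma(x)=d(x,\gamma x)$, let $|\gamma|=\inf d_\gamma$, and let $\Min(\gamma)$ be the set where this infimum is attained. The element $\gamma$ is \emph{semisimple} if $\Min(\gamma)\neq\emptyset$ and \emph{parabolic} otherwise. The group $\Gamma$ is torsion free. We use the following facts from \cite[II.2, II.6, II.7]{BH}.
\begin{itemize}
\item The function $d_\gamma$ is convex. Nonzero powers of parabolics are parabolic.
\item The nearest point projection to a closed convex set is $1$-Lipschitz. If the set is $\gamma$-invariant, then the projection does not increase $d_\gamma$.
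\item If $s\neq1$ is semisimple, then $\Min(s)=Y\times\R$ and $s$ acts trivially on $Y$. An isometry commuting with $s$ acts on $\Min(s)$ by an isometry of $Y$ and a translation of $\R$. A product of commuting semisimple elements is semisimple.
\item (Flat torus theorem.) A finitely generated abelian subgroup of $\Gamma$ consisting of semisimple elements acts as a lattice of translations on a flat that lies in all of their $\Min$ sets.
\end{itemize}

\subsection{The boundary at infinity}\label{boundary}
We give $\partial_\infty X$ the sphere topology. The angle metric is $\angle=\sup_{x\in X}\angle_x$, so its closed balls are closed in that topology. We write $b_\eta$ for a Busemann function centered at $\eta$. If $\Omega\subset\partial_\infty X$ is nonempty, closed, and has $\angle$-diameter at most $\pi/2$, then the function $\sup_{\eta\in\Omega}\angle(\cdot,\eta)$ has a unique minimum point, and its value there is less than $\pi/2$ (see \cite[Appendix 3]{BGS}, or the account in the appendices of \cite{AN1}). This point is the \emph{center} of $\Omega$.

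\subsection{Margulis lemma}
Let $\Gamma_r(x)$ be the group generated by the finitely many $\gamma\in\Gamma$ with $d_\gamma(x)<r$. There are constants $0<\mu\leq1$ and $I$, depending only on $n$, such that for $r\leq\mu$ this group has a nilpotent subgroup of index at most $I$ \cite{BGS}. Thick parts are compact because the volume is finite.

\subsection{Local structure}\label{local}
We need one result from the theory of collapse with bounded curvature, due to Cheeger, Fukaya and Gromov \cite[Appendix 1]{CFG} and to Ghanaat, Min-Oo and Ruh \cite{GMR}; see also \cite{Fu}.

\emph{There is $c=c(n)\in(0,1)$ such that, for every point $x$ of a complete $n$-manifold with sectional curvatures in $[-1,1]$ and every $0<\delta\leq1$, there is an open set $U$ with
\[
\overline B(x,c\delta)\subset U\subset B(x,\delta)
\]
that is diffeomorphic to a vector bundle over a closed infranilmanifold.}

The case of general $\delta$ follows from the case $\delta=1$ by rescaling. The infranilmanifold may be a point. We only use that it is aspherical and that its fundamental group is virtually nilpotent, with Hirsch length equal to its dimension.

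\subsection{Homology}
Fix a $\Gamma$-module $V$. If $\Gamma$ acts on a pair $(E,E')$ by covering transformations, we write $H^\Gamma_q(E,E')$ for the singular homology of the quotient pair with local coefficients in $V$. For a closed invariant set $Z\subset E$ we put $H^\Gamma_q(E|Z)=H^\Gamma_q(E,E\setminus Z)$. A class in this group can be \emph{restricted} to a smaller closed invariant set, and there is a natural Mayer--Vietoris sequence
\begin{equation}\label{mv}
H^\Gamma_{q+1}(E|Z_1\cap Z_2)\xrightarrow{\ \partial\ }H^\Gamma_q(E|Z_1\cup Z_2)\to H^\Gamma_q(E|Z_1)\oplus H^\Gamma_q(E|Z_2).
\end{equation}

\section{A center of mass that ignores closed geodesics}\label{centers}

Call a subgroup of $\Gamma$ \emph{cuspidal} if it is finitely generated, virtually nilpotent, and contains a parabolic. In this section we give each cuspidal group a rank and a point at infinity. Neither changes when the group is enlarged by semisimple elements. We write $h$ for Hirsch length, and recall that roots are unique in torsion free nilpotent groups.

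\subsection{Rank}
\begin{lemma}\label{nilpotent}
In a finitely generated nilpotent group $N<\Gamma$, the semisimple elements form a central subgroup $S(N)$. If $N$ contains a parabolic, then its center does too.
\end{lemma}
\begin{proof}
Suppose $s\in N$ is semisimple and not central. Take $g$ not commuting with $s$ in the first term of the upper central series where there is one. The conjugates $g^ksg^{-k}$ differ from $s$ by elements of the previous term. So they commute with $s$, and hence with each other. They are distinct by uniqueness of roots, and they are semisimple with equal translation lengths. This contradicts the flat torus theorem. So the semisimple elements are central, and therefore form a subgroup.

For the second statement we may assume $N$ is not abelian. Then there is a central element $z\neq1$ in $[N,N]$. If $z$ were semisimple, translation along the $\R$-factor of $\Min(z)$ would be a homomorphism $N\to\R$ that does not kill $z$.
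\end{proof}

Let $G$ be cuspidal and let $N<G$ be nilpotent of finite index. The \emph{rank} of $G$ is
\[
\rk G=h(N/S(N)).
\]
It does not depend on $N$, and $1\leq\rk G\leq h(N)\leq n$. Two properties follow directly from the definition.
\begin{itemize}
\item[(R1)] If $G'<G$ is cuspidal, then $\rk G'\leq\rk G$. Equality holds exactly when $(N\cap G')S(N)$ has finite index in $N$.
\item[(R2)] If $Q<G$ contains no parabolic, then $h(G)-h(Q)\geq\rk G$.
\end{itemize}

\subsection{Directions in which one parabolic gets short}
Let $a$ be parabolic. For $\tau>0$ let $\pi_\tau$ be the nearest point projection to the convex set
\[
U(a,\tau)=\{x\in X\mid d_a(x)^2-|a|^2\leq\tau\}.
\]
As $\tau\to0$, the point $\pi_\tau(x)$ leaves every compact set. Let $L(a)\subset\partial_\infty X$ be the nonempty set of its accumulation points. Since $\pi_\tau$ is $1$-Lipschitz, if $\pi_{\tau_i}(x)\to\eta$ for one $x$, then this holds for all $x$.

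\begin{lemma}\label{directions}
Let $\eta\in L(a)$.
\begin{itemize}
\item[a)] If $a$ fixes $\zeta\in\partial_\infty X$, then $\angle(\eta,\zeta)\leq\pi/2$.
\item[b)] If $g$ commutes with $a$, then $b_\eta\circ g=b_\eta$.
\item[c)] If $s$ is semisimple and commutes with $a$, then $L(as)=L(a)$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix any $x\in X$ and let $y_i=\pi_{\tau_i}(x)\to\eta$.

a) The ray from $y_i$ to $\zeta$ stays in $U(a,\tau_i)$. So $\angle_{y_i}(x,\zeta)\geq\pi/2$ for large $i$, and therefore $\angle_x(y_i,\zeta)\leq\pi/2$. Let $i\to\infty$ and take the supremum over $x$.

b) Since $g$ preserves $U(a,\tau_i)$, we have $d(gx,y_i)\geq d(x,y_i)$. In the limit, $b_\eta(gx)\geq b_\eta(x)$. This holds for all $x$, and also for $g^{-1}$.

c) Assume $s\neq1$. The elements $a$ and $as$ act on $\Min(s)=Y\times\R$ by the same isometry of $Y$, and their translation lengths can be computed on $\Min(s)$. By Pythagoras,
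\[
d_a^2-|a|^2=d_{as}^2-|as|^2\qquad\text{on }\Min(s).
\]
So $U(a,\tau)$ and $U(as,\tau)$ meet $\Min(s)$ in the same set. Now choose $x\in\Min(s)$. The projection to $\Min(s)$ maps each of $U(a,\tau)$ and $U(as,\tau)$ into itself and does not increase the distance to $x$. So their nearest points to $x$ lie in $\Min(s)$, and hence are equal.
\end{proof}

\subsection{The center}
Let $G$ be cuspidal, let $N<G$ be nilpotent of finite index, and let $Z$ be the center of $N$. Write $Z^m$ for the subgroup of $m$-th powers, and put
\[
\Omega(G)=\bigcap_{m\geq1}\ \overline{\bigcup\{L(a)\mid a\in Z^m\text{ is parabolic}\}}.
\]
By Lemma \ref{nilpotent} this is a directed intersection of nonempty compact sets, so it is nonempty. Replacing $N$ by a finite index subgroup replaces $Z$ by a finite index subgroup, so $\Omega(G)$ does not depend on $N$.

The conclusions of Lemma \ref{directions} a) and b) are closed conditions on $\eta$. So for every $\eta\in\Omega(G)$,
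\begin{align}
&\angle(\eta,\zeta)\leq\pi/2\quad\text{whenever $Z$ fixes $\zeta$, and}\label{angle}\\
&b_\eta\circ g=b_\eta\quad\text{whenever $g$ centralizes $Z$.}\label{horo}
\end{align}
By (\ref{horo}) the group $Z$ fixes $\Omega(G)$ pointwise, and then (\ref{angle}) shows that $\Omega(G)$ has diameter at most $\pi/2$. Let $\xi_G$ be its center, as in \ref{boundary}. Then
\begin{equation}\label{strict}
\angle(\eta,\xi_G)<\pi/2\qquad\text{for all }\eta\in\Omega(G).
\end{equation}
The construction gives $\xi_{\gamma G\gamma^{-1}}=\gamma\xi_G$. In particular, $G$ fixes $\xi_G$.

\begin{proposition}\label{same}
If $G'<G$ are cuspidal groups of the same rank, then $\xi_{G'}=\xi_G$.
\end{proposition}
\begin{proof}
Let $N'=N\cap G'$, let $Z'$ be its center, and let $S=S(N)$. By (R1) we may compute $\Omega(G)$ using $N'S$, whose center is $Z'S$. The parabolics in $(Z'S)^m$ are the products $as$ with $a\in(Z')^m$ parabolic and $s\in S^m$. So $\Omega(G)=\Omega(G')$ by Lemma \ref{directions} c).
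\end{proof}

\section{A complex at infinity and how to get there}\label{complex}

\subsection{Flows}
For $\zeta\in\partial_\infty X$ and $t\geq0$, let $\phi^\zeta_t\colon X\to X$ move each point a distance $t$ along its ray to $\zeta$. If $\gamma$ fixes $\zeta$, then $\phi^\zeta_t$ does not increase $d_\gamma$. Also
\begin{equation}\label{descent}
b_\eta(\phi^\zeta_t(x))\leq b_\eta(x)-t\cos\angle(\eta,\zeta).
\end{equation}
The next lemma adapts the divergent ray argument of \cite{AN1} to compositions of these maps.

\begin{lemma}\label{diverge}
Let $G_0,\dots,G_k$ be cuspidal groups with centers $\xi_i=\xi_{G_i}$. Suppose $G_i$ fixes $\xi_j$ whenever $i\leq j$. Let $B\subset X$ be bounded and $C\subset M$ compact. If $t_0+\dots+t_k$ is large enough, then
\[
\phi^{\xi_0}_{t_0}\circ\dots\circ\phi^{\xi_k}_{t_k}(B)
\]
projects to the complement of $C$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with total time going to infinity. After passing to a subsequence, there is an $i$ such that $t_i\to\infty$ while $t_0,\dots,t_{i-1}$ stay bounded. The flows with index less than $i$ move points a bounded distance. So we get points
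\[
y_m\in\phi^{\xi_i}_{t_i(m)}\circ\dots\circ\phi^{\xi_k}_{t_k(m)}(B)
\]
and elements $\gamma_m\in\Gamma$ for which $\gamma_my_m$ is bounded. Pick $\eta\in\Omega(G_i)$. By (\ref{angle}), (\ref{strict}) and (\ref{descent}), $b_\eta(y_m)\to-\infty$.

For each $g\in G_i$ the displacements $d_g(y_m)$ are bounded, so $\gamma_mg\gamma_m^{-1}$ takes only finitely many values. Since $G_i$ is finitely generated, we can pass to a subsequence in which every $\gamma_1^{-1}\gamma_m$ centralizes $G_i$. Then (\ref{horo}) shows that $b_\eta(y_m)=b_\eta(\gamma_1^{-1}\gamma_my_m)$ is bounded, a contradiction.
\end{proof}

\subsection{The complex}
Let $\K$ be the simplicial complex, with the weak topology, whose vertices are the pairs
\[
v(G)=(\xi_G,\rk G),\qquad G\text{ cuspidal},
\]
and whose simplices are the sets $\{v(G_0),\dots,v(G_k)\}$ coming from chains $G_0<\dots<G_k$. By Proposition \ref{same}, distinct vertices of a simplex have distinct ranks. So an element of $\Gamma$ that preserves a simplex fixes all its vertices, and the subcomplex $\K_r$ spanned by the vertices of rank at most $r$ satisfies
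\begin{equation}\label{dimension}
\dim\K_r\leq r-1.
\end{equation}

Write a point $p\in\K$ as $\sum p_i\,v(G_i)$ with the vertices in order of increasing rank, and define
\[
\phi^p_t=\phi^{\xi_{G_0}}_{tp_0}\circ\dots\circ\phi^{\xi_{G_k}}_{tp_k}.
\]
The point $\phi^p_t(x)$ depends continuously and equivariantly on $(x,p,t)$. If $\gamma$ fixes $p$, then $\phi^p_t$ does not increase $d_\gamma$. Lemma \ref{diverge} applies to every chain. So, as $t\to\infty$, the projection of $\phi^p_t(x)$ to $M$ goes to infinity, uniformly for $(x,p)$ in a compact set.

\subsection{Labels}\label{labels}
An increasing family of cuspidal groups $G(u)$, $1\leq u\leq2$, determines a point $\int_1^2v(G(u))\,du$ of $\K$, and $G(1)$ fixes this point. For $2s\leq\mu$ define
\[
\lambda_s\colon T_s\to\K,\qquad\lambda_s(x)=\int_1^2v(\Gamma_{us}(x))\,du.
\]
This map is equivariant. It is continuous because only finitely many groups occur near a given point $x$, and for all but finitely many $u$ the group $\Gamma_{us}(\cdot)$ is constant near $x$.

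\subsection{Points and labels that share a parabolic}
Stabilizers in $\K$ jump at faces, so we thicken the faces a little. Let $\theta=1/(3n)$. For $p\in\K$ and $1\leq u\leq2$, let $P_u(p)$ be the subgroup of $\Gamma$ fixing all the vertices that have weight at least $u\theta$ in $p$. Let $\kappa(p)$ be the point whose weights are proportional to $\max(p_i-2\theta,0)$. It is defined because some weight is at least $3\theta$. The groups $P_u(p)$ increase with $u$, and
\[
\Stab(p)<P_1(p)<P_2(p)<\Stab(\kappa(p)).
\]
For $s>0$ put
\[
D_s=\{(x,p)\in X\times\K\mid\Gamma_s(x)\cap P_1(p)\text{ contains a parabolic}\}.
\]
These sets are open and $\Gamma$-invariant, and they increase with $s$.

\section{No room at high rank}\label{highrank}

This section contains the dimension count. Fix $r$ with $1\leq r\leq n$. For a compact set $A\subset M$ with preimage $\widetilde A\subset X$, let
\[
Z(A,s)=(\widetilde A\times\K_r)\setminus D_s,\qquad\HH_q(A,s)=H^\Gamma_q\big(X\times\K_r\,|\,Z(A,s)\big).
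\]
There is a restriction map $\HH_q(A',s')\to\HH_q(A,s)$ whenever $A'\supset A$ and $s'\leq s$.

\subsection{One ball}
\begin{lemma}\label{oneball}
Let $0<\delta\leq\mu$ and $s>0$. Suppose $\Gamma_{c\delta}(x)$ is cuspidal of rank at least $r$. Let $B\subset B'$ be the closed balls in $M$ of radii $c\delta$ and $\delta$ about the image of $x$. Then
\[
\HH_q(B',s)\to\HH_q(B,s+4\delta)
\]
is zero for $q\geq n$.
\end{lemma}
\begin{proof}
(\emph{Step 1: passing to a product.}) Let $\Lambda=\Gamma_{s+2\delta}(x)$, and let $Y\subset Y'$ be the $\Lambda$-orbits of the closed balls in $X$ of radii $c\delta$ and $\delta$ about $x$. An element of $\Gamma\setminus\Lambda$ moves the open $s/2$-neighborhood of $Y'$ off itself. So we can identify $Y/\Lambda=B$ and $Y'/\Lambda=B'$. For $y\in Y'$ the triangle inequality gives
\[
\Gamma_s(y)<\Lambda<\Gamma_{s+4\delta}(y).
\]
Let $O\subset\K_r$ be the open set of those $p$ for which $\Lambda\cap P_1(p)$ contains a parabolic, and let $J=\K_r\setminus O$. Then
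\[
Z(B,s+4\delta)\subset\Gamma\cdot(Y\times J)\subset\Gamma\cdot(Y'\times J)\subset Z(B',s).
\]
By excision, it is enough to show that
\begin{equation}\label{product}
H^\Lambda_q(X\times\K_r\,|\,Y'\times J)\to H^\Lambda_q(X\times\K_r\,|\,Y\times J)
\end{equation}
is zero.

(\emph{Step 2: the label becomes a coefficient.}) Let $\K'\subset O$ be the union of the simplices of $\K_r$ that are fixed by some parabolic in $\Lambda$. The straight line homotopy from the identity to $\kappa$ does not increase any weight that is less than $\theta$. So it preserves $O$, as well as $\K'$, and $\kappa(O)\subset\K'$. Thus $\K'\hookrightarrow O$ is a homotopy equivalence. Let
\[
\mathcal C=C_*(\K_r,\K')\otimes V,
\]
where we use simplicial chains. By the Eilenberg--Zilber theorem, (\ref{product}) is the restriction map
\[
H_q(X/\Lambda\,|\,B';\mathcal C)\to H_q(X/\Lambda\,|\,B;\mathcal C)
\]
in homology with coefficients in the complex of $\Lambda$-modules $\mathcal C$. By (\ref{dimension}), $\mathcal C_i=0$ unless $0\leq i\leq r-1$.

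(\emph{Step 3: the count.}) By \ref{local} there is an open set $U$ between $B$ and $B'$ that is a vector bundle over an infranilmanifold $F$, of dimension $d$, say. Choose a closed disk bundle $U_0\subset U$ containing $B$. Our map factors through $H_q(U|U_0;\mathcal C)$. Filtering $\mathcal C$ by degree, we see that this group vanishes if all the groups
\[
H_{q-i}(U|U_0;\mathcal C_i)\cong H_{q-i-n+d}(\pi_1F;\mathcal C_i\otimes\omega),\qquad0\leq i\leq r-1,
\]
do. Here we used the Thom isomorphism, and $\omega$ is the orientation character of the bundle.

The image $G$ of $\pi_1F=\pi_1U$ in $\Lambda$ contains $\Gamma_{c\delta}(x)$, so it is cuspidal of rank at least $r$. The $\pi_1F$-module $\mathcal C_i\otimes\omega$ is a direct sum of modules induced from the stabilizers $Q<\pi_1F$ of simplices that are not in $\K'$. Such a $Q$ is the preimage of a subgroup of $G$ without parabolics. So (R2) gives $h(Q)\leq d-r$. Since $Q$ is finitely generated, torsion free and virtually nilpotent, its homological dimension is $h(Q)$. But
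\[
q-i-n+d\geq d-r+1,
\]
so the groups above vanish by Shapiro's lemma.
\end{proof}

\subsection{Many balls}
\begin{proposition}\label{manyballs}
There is $L\geq3$, depending only on $n$, such that the following holds whenever $L\epsilon\leq\mu$. Let $A\subset M$ be compact, and suppose $\Gamma_{3\epsilon}(x)$ is cuspidal of rank at least $r$ for all $x\in\widetilde A$. Let $A'$ be a compact set containing the closed $L\epsilon$-neighborhood of $A$. Then
\[
\HH_q(A',\epsilon)\to\HH_q(A,L\epsilon)
\]
is zero for $q\geq n$.
\end{proposition}
\begin{proof}
For $0\leq j\leq n$ define radii and thresholds by
\[
\delta_j=3\epsilon(2+1/c)^j,\qquad s_n=\epsilon,\qquad s_j=s_{j+1}+4\delta_j/c.
\]
Choose $L$ so that $\delta_n$ and $s_0$ are at most $L\epsilon$. Pick finitely many points $x_\alpha\in A$ whose $\delta_0$-balls cover $A$. Let $B^j_\alpha=\overline B(x_\alpha,\delta_j)$ and $A_j=\bigcup_\alpha B^j_\alpha$. The map in the statement factors through
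\begin{equation}\label{chain}
\HH_q(A_n,s_n)\to\HH_q(A_{n-1},s_{n-1})\to\dots\to\HH_q(A_0,s_0).
\end{equation}

The version of (\ref{mv}) for a finite closed cover is a natural spectral sequence
\[
E^1_{-a,b}(j)=\bigoplus_{\alpha_0<\dots<\alpha_a}\HH_b\big(B^j_{\alpha_0}\cap\dots\cap B^j_{\alpha_a},\,s_j\big)\ \Longrightarrow\ \HH_{b-a}(A_j,s_j).
\]
If one of these intersections is nonempty, then
\[
\bigcap_iB^j_{\alpha_i}\ \subset\ B^j_{\alpha_0}\ \subset\ \overline B(x_{\alpha_0},\delta_j/c)\ \subset\ \bigcap_iB^{j+1}_{\alpha_i}.
\]
Lemma \ref{oneball}, applied to the two balls in the middle, shows that the map $E^1_{-a,b}(j+1)\to E^1_{-a,b}(j)$ is zero for $b\geq n$.

The space $(X\times\K_r)/\Gamma$ is a polyhedron of dimension at most $2n-1$, so its homology relative to an open subset vanishes in degrees $b\geq2n$. Hence only terms with $0\leq a\leq n-1$ contribute to a total degree $q\geq n$, and all of them have $b\geq n$. So each group in (\ref{chain}) has a filtration with $n$ steps, and each map is zero on the associated graded groups. A composition of $n$ such maps is zero.
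\end{proof}

\section{The way back from infinity}\label{back}

From now until the appendix, $M$ has parabolic ends. Let $\epsilon_n=\mu/(4L)$, fix $\epsilon\leq\epsilon_n$, and write
\[
T=T_\epsilon,\qquad s=L\epsilon,\qquad\lambda=\lambda_\epsilon,\qquad\lambda'=\lambda_{2s},\qquad D=D_s\cap(T\times\K).
\]
The hypothesis on the ends says that $M\setminus(T/\Gamma)$ is compact. So Lemma \ref{diverge} can be used to conclude that points lie in $T$.

Replacing the second endpoint of a segment by its label gives a map
\[
j\colon T\times T\to T\times\K,\qquad j(x,y)=(x,\lambda(y)).
\]
A parabolic that moves $x$ less than $\epsilon$ fixes $\lambda(x)$, so $j(\Delta)\subset D_\epsilon$. The goal of this section is to show that $j$ loses no homology, even when we enlarge $D_\epsilon$ to $D_s$.

\begin{proposition}\label{wayback}
There is a homomorphism
\[
\Theta\colon H^\Gamma_q(T\times\K,D)\to H^\Gamma_q(T\times T,\Delta)
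\]
with $\Theta\circ j_*=\mathrm{id}$. Moreover, let $F\subset T$ be $\Gamma$-invariant. If $\beta$ is represented by a relative cycle in $F\times\K$, then $\Theta(\beta)$ is represented by one in $F\times T$.
\end{proposition}
\begin{proof}
For $t\geq0$ let
\[
\Psi_t(x,p)=\big(x,\phi^{\kappa(p)}_t(x)\big).
\]
We first connect the two entries by a path when $(x,p)\in D$. For such a pair put
\[
w=w(x,p)=\int_1^2v\big(\Gamma_{us}(x)\cap P_u(p)\big)\,du.
\]
The groups in this formula are cuspidal and increase with $u$, and $w$ is continuous for the reason given in \ref{labels}. Each of these groups lies in $\Gamma_{2s}(x)\cap P_2(p)$, so
\begin{equation}\label{fixes}
\text{the groups defining $w$ fix both $\lambda'(x)$ and $\kappa(p)$.}
\end{equation}
Let $\sigma_t(x,p)$ be the concatenation of the three paths
\[
\phi^{\lambda'(x)}_{at}(x),\qquad
\phi^w_{at}\circ\phi^{\lambda'(x)}_{(1-a)t}(x),\qquad
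\phi^w_{(1-a)t}\circ\phi^{\kappa(p)}_{at}(x),\qquad0\leq a\leq1.
\]
It runs from $x$ to $\phi^{\kappa(p)}_t(x)$, and depends continuously and equivariantly on $(x,p,t)$.

The first path always lies in $T$, because $\Gamma_\epsilon(x)$ fixes $\lambda'(x)$. The points of the other two are obtained from $x$ by flowing for total time $t$, and by (\ref{fixes}) the flows are in the order required by Lemma \ref{diverge}. On a compact subset of $D$ only finitely many simplices and groups occur. So on such a set $\sigma_t$ lies in $T$ for all large $t$. Likewise, $\Psi_t$ maps any compact subset of $T\times\K$ into $T\times T$ for all large $t$.

Now let $z$ be a relative cycle of $(T\times\K,D)/\Gamma$. For large $t$, take $\Psi_t(z)$ and attach the track of $\partial z$ under the homotopy $(x,\sigma_t(x,p))$. This is a relative cycle of $(T\times T,\Delta)/\Gamma$. Increasing $t$ changes it by a homotopy, and the same construction can be applied to a homology between two cycles. So we get a homomorphism $\Theta$. The first coordinate is never moved, which proves the last statement.

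It remains to compute $\Theta(j_*z)$ for a relative cycle $z$ of $(T\times T,\Delta)/\Gamma$. We have $\Psi_tj(x,y)=(x,\phi_t^{\kappa\lambda(y)}(x))$. Slide the starting point of the flow from $x$ to $y$ along the geodesic between them. This is a homotopy to
\[
(x,y)\mapsto\big(x,\phi_t^{\kappa\lambda(y)}(y)\big).
\]
It is stationary on $\Delta$, and for large $t$ it keeps $z$ in $T\times T$ by Lemma \ref{diverge}. Next, decrease $t$ to $0$, both in this map and in the paths $\sigma_t(y,\lambda(y))$ attached along $\Delta$. Let $\gamma$ be a parabolic with $d_\gamma(y)<\epsilon$. It fixes $\lambda(y)$, $\kappa\lambda(y)$ and $\lambda'(y)$. It belongs to all the groups defining $w(y,\lambda(y))$, so it fixes that point too. Hence none of the flows involved increases $d_\gamma$, and everything stays in $T$. At $t=0$ we have $z$, plus a chain in $\Delta$.
\end{proof}

\section{Taking turns}\label{turns}

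Filter $T$ by the sets
\[
F_r=\{x\in T\mid\rk\Gamma_{2\epsilon}(x)\leq r\}.
\]
Then $F_0=\emptyset$, $F_n=T$, and $\lambda(F_r)\subset\K_r$.

\begin{proposition}\label{turn}
Let $q\geq n-1$ and $1\leq r\leq n$. If a class in $H^\Gamma_q(T\times T,\Delta)$ is represented by a relative cycle in $T\times F_r$, then it is also represented by one in $F_{r-1}\times T$.
\end{proposition}
\begin{proof}
Let $z$ be the given cycle. Let $E=T\times\K_r$ and $Z'=E\setminus D_\epsilon$. Then $j(z)$ defines a class
\[
\beta\in H^\Gamma_q(E|Z').
\]
Let $\ell$ be the distance in $M$ from a base point, and regard it as a function on $E$ through the first coordinate. Choose $R$ so large that $\ell<R-1$ on $j(z)$ and on $M\setminus(T/\Gamma)$.

\medskip
\noindent\textbf{Sweeping across a slab.} By the choice of $R$, the class $\beta$ restricts to zero on $Z'\cap\{\ell\geq R-1\}$. Now apply to $z$ the homotopy
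\[
(x,y)\mapsto\big(\phi^{\lambda(x)}_t(x),\lambda(y)\big),\qquad t\geq0.
\]
A parabolic that moves $x$ less than $\epsilon$ fixes $\lambda(x)$, and so it also moves $\phi^{\lambda(x)}_t(x)$ less than $\epsilon$. Therefore the homotopy keeps $z$ in $E$ and $\partial z$ in $D_\epsilon$. By Lemma \ref{diverge} it eventually carries $z$ into $\{\ell>R+1\}$. So $\beta$ restricts to zero on $Z'\cap\{\ell\leq R+1\}$ as well.

Let $A'=\{R-1\leq\ell\leq R+1\}\subset M$. By (\ref{mv}) and excision,
\[
\beta=\partial\beta'\qquad\text{for some }\beta'\in\HH_{q+1}(A',\epsilon).
\]

\medskip
\noindent\textbf{Discarding the part of high rank.} Let $W$ be the closure of $T\setminus F_{r-1}$ in $T$. For $x\in W$ the group $\Gamma_{3\epsilon}(x)$ has rank at least $r$. Put
\[
Z=(W\times\K_r)\setminus D,\qquad A=(W/\Gamma)\cap\{\ell=R\}.
\]
The set $A$ is compact, and $A'$ contains its closed $L\epsilon$-neighborhood. The set $Z\subset Z'$ is closed in $E$. It is the union of $Z\cap\{\ell\leq R\}$ and $Z\cap\{\ell\geq R\}$, whose intersection is $Z(A,L\epsilon)$. By naturality of (\ref{mv}), the restriction of $\beta$ to $Z$ is the boundary of the image of $\beta'$ in $\HH_{q+1}(A,L\epsilon)$. Since $q+1\geq n$, that image is zero by Proposition \ref{manyballs}.

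So the image of $\beta$ in $H^\Gamma_q(E,E\cap D)$ comes from $H^\Gamma_q(E\setminus Z,E\cap D)$. The set $E\setminus Z$ is the union of the open sets $(T\setminus W)\times\K_r$ and $E\cap D$. By excision, the class $j_*[z]\in H^\Gamma_q(T\times\K,D)$ is represented by a relative cycle in $(T\setminus W)\times\K_r\subset F_{r-1}\times\K$. Proposition \ref{wayback} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Proposition \ref{turn} also holds with the two factors interchanged. So a class of degree at least $n-1$ is represented successively in
\[
T\times F_n,\qquad F_{n-1}\times T,\qquad T\times F_{n-2},\qquad\dots
\]
After $n$ steps it is represented by the empty cycle.
\end{proof}

\section{Finishing the proofs of Theorems \ref{main} and \ref{degree}}

Take $\epsilon\leq\epsilon_n$ small enough that $T\neq X$. Let $C\subset M$ be a compact, smooth, codimension zero submanifold whose interior contains $M\setminus(T/\Gamma)$, and let $\widetilde C$ be its preimage in $X$. We show that $C$ cannot be pushed into $T/\Gamma$ even on the level of chains.

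\begin{proposition}\label{nosection}
Let $\F$ be a field over which $M$ is orientable. There is no $\Gamma$-equivariant, augmentation preserving chain map $\psi\colon C_*(\widetilde C;\F)\to C_*(T;\F)$.
\end{proposition}
\begin{proof}
Pick $o\in M\setminus(T/\Gamma)$. The chain $C$ generates $H_n(M|o;\F)$, and $H_n(M;\F)=0$ because $M$ is noncompact. So $[\partial C]$ is nonzero in $H_{n-1}(M\setminus o;\F)$, and hence in $H_{n-1}(T/\Gamma;\F)$.

Suppose $\psi$ exists. The Alexander--Whitney diagonal, followed by $1\otimes\psi$ and the cross product, is an equivariant chain map
\[
C_*(\partial\widetilde C)\to C_*(T)\otimes C_*(\widetilde C)\to C_*(T)\otimes C_*(T)\to C_*(T\times T).
\]
It takes $[\partial C]$ to a class $\alpha\in H_{n-1}((T\times T)/\Gamma;\F)$. The first projection of $\alpha$ to $T/\Gamma$ is $[\partial C]\neq0$. The second is $\psi_*[\partial C]$, which is zero because $\partial C$ bounds in $C$. But Theorem \ref{pairs} says that $\alpha$ comes from the diagonal, where the two projections agree.
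\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For all small $\epsilon'$ we have $C\subset M_{\geq\epsilon'}$, and then $M_{<\epsilon'}\subset T/\Gamma$. A homotopy of $M_{\geq\epsilon'}$ into $M_{<\epsilon'}$ would lift to give an equivariant map $\widetilde C\to T$. This contradicts Proposition \ref{nosection} for $\F=\Z/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
Triangulate both manifolds, make $f$ simplicial, and identify $\pi_1M'$ with $\Gamma$. We work with the simplicial chain complexes of the universal covers, which are finite free $\Z\Gamma$-complexes, and with their $\Z\Gamma$-duals. To keep the notation light we write them as $C_*(M')$, $C^*(M')$, and so on. Let
\[
f_{\mathrm{rel}}\colon C_*(M',\partial M')\to C_*(\overline M,\partial\overline M)
\]
be the induced map. Naturality of the cap product gives a chain homotopy
\[
f_{\mathrm{rel}}\circ([M']\cap-)\circ f^*\ \simeq\ \deg f\cdot([\overline M]\cap-).
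\]
The cap products are chain equivalences by Poincar\'e duality, and so is $f^*\colon C^*(\overline M)\to C^*(M')$. Thus $f_{\mathrm{rel}}$ is homotopic to $\deg f$ times a chain equivalence.

Suppose a prime $p$ divides $\deg f$, and reduce everything mod $p$. Then $f_{\mathrm{rel}}$ is null homotopic. The composition
\[
C_*(M')\to C_*(\overline M)\to C_*(\overline M,\partial\overline M)
\]
factors through $f_{\mathrm{rel}}$, and its first map is a chain equivalence. So its second map is null homotopic. Lift a null homotopy to an equivariant map $H\colon C_*(\overline M)\to C_{*+1}(\overline M)$. Then $1-\partial H-H\partial$ is an equivariant, augmentation preserving chain map $C_*(\overline M)\to C_*(\partial\overline M)$. Pushing $\partial\overline M$ along a collar into $T/\Gamma$ and passing to singular chains, we get a chain map that Proposition \ref{nosection} forbids.

So $\deg f=\pm1$, and $f_{\mathrm{rel}}$ is a chain equivalence over $\Z\Gamma$. The statement about the boundaries follows from the five lemma.
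\end{proof}

\section{Appendix: When are the ends parabolic?}

Sets of minimal displacement tend to cover a collapsed region that has no parabolics. This principle appears in the work of Cao, Cheeger and Rong \cite{CCR} on closed manifolds. Here is the form of it that we need.

\begin{proposition}\label{criterion}
Suppose there is $\epsilon_0>0$ such that $\Min(\gamma)$ has empty interior for every $\gamma\neq1$ with $|\gamma|<\epsilon_0$. Then $M$ has parabolic ends.
\end{proposition}

The hypothesis clearly holds if there are no arbitrarily short closed geodesics. It holds in negative curvature, where $\Min(\gamma)$ is at most a line. It holds for analytic metrics too: if $d_\gamma$ is constant on an open set, then it is constant on $X$, and $|\gamma|$ is at least twice the injectivity radius at a fixed base point.

\begin{proof}
Take $r>0$ with $2r\leq\mu$ and $I!\,r<\epsilon_0$. For a group $G=\Gamma_{ur}(x)$ with $1\leq u\leq2$, let $G^*$ be the normal nilpotent subgroup generated by the $I!$-th powers, and put
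\[
Y(G)=\bigcap_{g\in S(G^*)}\Min(g).
\]
By Lemma \ref{nilpotent} and the flat torus theorem, this is a nonempty, closed, convex set. It is $G$-invariant, and it shrinks as $G$ grows.

For $x\in X$ let $y_u$ be the nearest point to $x$ in $Y(\Gamma_{ur}(x))$, and let $\Phi(x)$ be the point minimizing $\int_1^2d(\cdot,y_u)^2\,du$. The map $\Phi$ is equivariant, and it is continuous as in \ref{labels}. Such a barycenter lies in the closed convex hull of the $y_u$, and if each $y_u$ is moved by at most some distance, then so is the barycenter \cite{St}. It follows that
\[
\Phi(x)\in Y(\Gamma_r(x))\qquad\text{and}\qquad d_\gamma(\Phi(x))\leq d_\gamma(x)\ \text{ for all }\gamma\in\Gamma_r(x).
\]
By convexity of $d_\gamma$, the geodesic homotopy from the identity to $\Phi$ preserves $M_{<r'}$ for all $r'\leq r$. So it is a proper homotopy on $M$. Hence $\Phi\colon M\to M$ has degree one mod $2$ and is onto.

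Now suppose $d_\gamma(x)<r$ for some $\gamma\neq1$. If $\gamma$ is parabolic, then $\Phi(x)\in T_r$. If it is semisimple, then $\Phi(x)\in\Min(\gamma^{I!})$, which is convex with empty interior and so has measure zero. Therefore $T_r/\Gamma$ contains almost every point of the complement of the compact set $\Phi(M_{\geq r})$, and $T_{2r}/\Gamma$ contains all of it. Since $r$ can be arbitrarily small, $M$ has parabolic ends.
\end{proof}

\end{document}
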